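# The Komlós–Major–Tusnády rate for strongly mixing sequences

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $(X_i)$ be a centered, strictly stationary sequence in $\mathbb R^d$ with strong mixing coefficients $\alpha(k)$, and let $Q$ be the quantile function of $|X_0|$. For every $p>2$ we prove that if $E|X_0|^p<\infty$ and $\sum_k k^{p-2}\int_0^{\alpha(k)}Q^p<\infty$, then the partial sums can be approximated by a Brownian motion with almost sure error $o(n^{1/p})$. This is the optimal rate for independent summands. It proves a conjecture of Merlevède and Rio, without the logarithmic factor and without the restriction $p\le4$ in that conjecture. We also obtain this rate for polynomially $\rho$-mixing sequences with only $p$ moments. The main step is to show that block sums become almost independent in total variation once a suitable coboundary is added.

## 1. Introduction

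Let $(X_i)_{i\in\mathbb Z}$ be a centered, strictly stationary sequence in $\mathbb R^d$, and let $S_n=X_1+\dots+X_n$. For $\sigma$-fields $\mathcal A,\mathcal B$ put
$$\alpha(\mathcal A,\mathcal B)=\sup_{A\in\mathcal A,\,B\in\mathcal B}|P(A\cap B)-P(A)P(B)|.$$
Let $\alpha(k)$ be this coefficient for $\sigma(X_i:i\le0)$ and $\sigma(X_i:i\ge k)$, and let $\rho(k)$ be their maximal correlation. For a random vector $A$ put $Q_A(u)=\inf\{t\ge0:P(|A|>t)\le u\}$, and write $Q=Q_{X_0}$.

For i.i.d. real summands with $E|X_0|^p<\infty$, $p>2$, Komlós, Major and Tusnády [17] and Major [18] constructed a Brownian motion $W$ with $S_n-W(n)=o(n^{1/p})$ a.s. For strongly mixing sequences, the natural counterpart of the moment assumption is
$$E|X_0|^p<\infty\quad\text{and}\quad\sum_{k\ge1}k^{p-2}\int_0^{\alpha(k)}Q^p(u)\,du<\infty.\tag{A}$$

### Previous results

The first three results below concern $d=1$.

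- Shao and Lu [27] obtained the rate $n^{1/p}$ times a power of $\log n$ for $2<p\le4$. They assumed $E|X_0|^r<\infty$ and $\sum\alpha(k)^{1/p-1/r}<\infty$ for some $r>p$.
- Merlevède and Rio [20, §1] conjectured that this result holds under (A). Under (A) they proved the rate $O(n^{1/p}(\log n)^{1/2-1/p})$ for $p<3$, and a rate with a larger logarithmic factor for $p=3$.
- Dedecker, Merlevède and Rio [9] treated bounded variables under (A) for $p\le4$. Their rate is $o(n^{1/p}(\log n)^{1/2-1/p})$ for $p\notin\{3,4\}$, and $o(n^{1/p}(\log n)^{1/2+\epsilon})$ for $p\in\{3,4\}$.
- For bounded, exponentially mixing vectors, the rate $o(n^{1/4+\epsilon})$ is known; see Gouëzel [12] and Hafouta [13].

The papers [9, 12, 20] use weaker notions of dependence, so they also cover some non-mixing processes.

Rates better than $n^{1/4}$ have been obtained under additional structure: functions of i.i.d. innovations [3, 16], regenerative Markov chains and random iterates [21, 7], and Young towers [6]. To my knowledge, no such rate was known from mixing and moment assumptions alone.

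### New results

**Theorem 1.** *Let $p>2$ and $d\ge1$, and assume (A). Then $\Sigma=\lim n^{-1}\operatorname{Cov}(S_n)$ exists. On an extension of the probability space there is a Brownian motion $W$ with covariance $\Sigma$, possibly singular, such that*
$$|S_n-W(n)|=o(n^{1/p})\quad\text{a.s.}\tag{1}$$

**Theorem 2.** *The same conclusion holds if $p>2$, $E|X_0|^p<\infty$, and $\rho(k)=O(k^{-\theta})$ for some $\theta>p/2-1$.*

Theorem 1 is sharp in two respects. For i.i.d. sequences, (A) reduces to $E|X_0|^p<\infty$, which is necessary for (1) [5]. For bounded sequences, (A) reduces to $\sum k^{p-2}\alpha(k)<\infty$, and this cannot be weakened to $\alpha(k)=O(k^{1-p})$. Indeed, [8, Theorem 2.2] gives a bounded sequence with that mixing rate for which every coupling has $\limsup(n\log n)^{-1/p}|S_n-W(n)|>0$ a.s. We do not claim that the range of $\theta$ in Theorem 2 is optimal.

Both theorems follow from one criterion. Throughout,
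$$\kappa=p/2-1.$$

**Theorem 3.** *Let $p>2$, and assume the following.*

- **(H1)** *$S_n/\sqrt n$ converges in law to $N(0,\Sigma)$.*
- **(H2)** *$\alpha(k)=O(k^{-\theta})$ for some $\theta>\kappa$.*
- **(H3)** *For every $q>p$ there are a constant $C_q$ and a nonincreasing function $H_q\ge0$, with $\int_0^\infty y^{p-1}H_q(y)\,dy<\infty$, such that*
$$P\Big(\max_{j\le k}|S_j|>y\Big)\le C_qk^{q/2}y^{-q}+kH_q(y)\qquad(k\ge1,\ y>0).$$

*Then $n^{-1}\operatorname{Cov}(S_n)\to\Sigma$, and (1) holds on an extension of the probability space.*

### Method

Our covariance estimates use a doubling recursion, as in the iterative block-size idea by which Matsui [19] removes an $\epsilon$-loss from Peligrad's central limit theorem [22]. There, a crude a priori bound on the sums is used to choose the length of the stretch sacrificed at a cut. The doubling recursion for the variance is then run again with that length.

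Two of our steps resemble these passes. The a priori bound (H3) determines the length of a window around each cut (Lemma 6), and this choice avoids a loss of $n^\epsilon$ in (1). The doubling recursion is then run on the resulting blocks and determines their covariance to high precision.

The new point is that the window is not discarded, since the accumulated cost of discarded pieces would be too large. Instead we move a random amount $\xi$ from one side of the cut to the other. We choose $\xi$ so that the mixed moments of the two sides factorize up to a high order (Lemma 7). A screening estimate (Lemma 8) turns this local identity into near independence from the entire past.

Decoupling through smoothed characteristic functions goes back to Berkes and Philipp [4] and Gouëzel [12]. The product expansions in Lemmas 8 and 9 are in the spirit of Tikhomirov [28] and Heinrich [14]. As in [3], the last step applies a Sakhanenko-type theorem to independent blocks.

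## 2. Tools, and reduction to Theorem 3

We work on a sequence space with shift $T$. It carries $(X_i)$ and an independent i.i.d. sequence $(\zeta_i)$ of standard Gaussian vectors in $\mathbb R^d$. For an interval $I$ of integers, put
$$S(I)=\sum_{i\in I}X_i,\qquad\mathcal F(I)=\sigma(X_i,\zeta_i:i\in I).$$
A variable *lives on* $I$ if it is $\mathcal F(I)$-measurable. Adjoining the $\zeta_i$ does not change $\alpha(k)$, as one sees by integrating them out. For complex variables, $\operatorname{Cov}(F,G)=E[FG]-EF\,EG$, without conjugation. Constants $C$ may depend on the law of the process and on fixed parameters, but never on block lengths or frequencies.

We use the following known results.

**Covariance inequalities** [29], [23, Theorem 1.1]. If bounded complex variables $F_1,\dots,F_r$ live on intervals at mutual distance at least $m$, then
$$\Big|E\prod F_j-\prod EF_j\Big|\le16(r-1)\,\alpha(m)\prod\|F_j\|_\infty.\tag{2}$$
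For real square-integrable $A,B$, with $\alpha=\alpha(\sigma(A),\sigma(B))$,
$$|\operatorname{Cov}(A,B)|\le2\int_0^{2\alpha}Q_A(u)Q_B(u)\,du.\tag{3}$$

**Berbee's lemma** [1]. Put $\beta(\mathcal A,Z)=E\,d_{TV}(\mathcal L(Z\mid\mathcal A),\mathcal L(Z))$. This dominates $\alpha(\mathcal A,\sigma(Z))$. Using $\mathcal A$, $Z$ and an independent uniform variable, one can construct $Z^*$ that has the law of $Z$, is independent of $\mathcal A$, and satisfies $P(Z^*\ne Z)=\beta(\mathcal A,Z)$.

**Coupling of independent vectors** (Sakhanenko [24] for $d=1$; Götze and Zaitsev [11, Theorem 2]). Let $q>2$. Let $Z_1,\dots,Z_N$ be i.i.d. and centered in $\mathbb R^d$, with a nonsingular covariance $\Gamma$ of condition number at most $2$. They can be coupled with i.i.d. $N(0,\Gamma)$ vectors $G_j$ so that
$$E\max_{J\le N}\Big|\sum_{j\le J}(Z_j-G_j)\Big|^q\le C(q,d)\,N\,E|Z_1|^q.\tag{4}$$

Couplings are realized on a given space by adjoining independent uniform variables.

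**Proof of Theorems 1 and 2 from Theorem 3.** The hypotheses of both theorems pass to linear functionals of $X_i$. Condition (H1) can be checked by the Cramér–Wold device, and (H3) coordinatewise. We therefore take $d=1$ when checking these two conditions. We may assume that $X_0$ is not a.s. zero.

*Assume (A).* Then $\sum_k\int_0^{\alpha(k)}Q^2<\infty$. So the covariances are absolutely summable by (3), and (H1) is the central limit theorem of Doukhan, Massart and Rio [10]. Since $\int_0^aQ^p\ge aE|X_0|^p$, we have $\sum k^{p-2}\alpha(k)<\infty$. By monotonicity, (H2) holds with $\theta=p-1$.

Let $R(u)=Q(u)\,(1+\#\{k\ge1:u<2\alpha(k)\})$. Condition (A) gives $\int_0^1R^{p-1}Q<\infty$. Rio's Fuk–Nagaev inequality [23, Theorem 6.2] gives, for $q\ge1$ and $y>0$,
$$P\Big(\max_{j\le k}|S_j|\ge4y\Big)\le4\Big(1+\frac{y^2}{qs_k^2}\Big)^{-q/2}+\frac{4k}y\int_0^1Q(u)\mathbf 1\{R(u)\ge y/q\}\,du,$$
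where $s_k^2=\sum_{i,j\le k}|\operatorname{Cov}(X_i,X_j)|\le Ck$. The coefficient of $k$ in the last term is nonincreasing in $y$. Its integral against $y^{p-1}dy$ is a constant times $\int_0^1R^{p-1}Q$. This proves (H3).

*Assume the hypotheses of Theorem 2.* Then (H2) holds because $\alpha\le\rho$. Since $\sum\rho(2^i)<\infty$, Ibragimov's theorem [15] gives the convergence of $\operatorname{Var}(S_n)/n$ and (H1).

Shao's inequality [26, Theorem 1.1] states that a centered stationary sequence $(X_i')$ with $\sum\rho^{2/q}(2^i)<\infty$, $q\ge2$, satisfies
$$E\max_{j\le k}|S_j'|^q\le C\big(k^{q/2}\|X_0'\|_2^q+kE|X_0'|^q\big),$$
where $C$ depends only on $q$ and $\rho(\cdot)$. Apply it to the centered version of $X_i\mathbf 1\{|X_i|\le y\}$, and bound the remaining part in $L^1$. This gives (H3) with
$$H_q(y)=C\,E\min\{|X_0|/y,\ (|X_0|/y)^q\}.$$
Indeed $\int y^{p-1}H_q(y)\,dy=CE|X_0|^p$, because $1<p<q$. ∎

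From now on we assume (H1)–(H3). Monotonicity gives $H_q(y)\le Cy^{-p}$. Hence $|S_n|^2/n$ is uniformly integrable, and $n^{-1}\operatorname{Cov}(S_n)\to\Sigma$.

## 3. The doubling recursion

Say that a random vector $A$ has *size* $M\ge1$ if, for every $q>p$,
$$P(|A|>y)\le C_q\big(M^{q/2}y^{-q}+My^{-p}\big)\qquad(y>0),\tag{5}$$
with constants independent of $M$. By (H3), a sum of $O(M)$ consecutive $X_i$ has size $M$. So does a sum of boundedly many vectors of size $M$.

**Lemma 4.** *For each $\vartheta>\kappa$ there is $\lambda\in(\kappa,\vartheta)$, $\lambda\ne1$, with the following property. If $A,B$ have size $M$ and $\alpha(\sigma(A),\sigma(B))\le CM^{-\vartheta}$, then $\|\operatorname{Cov}(A,B)\|\le CM^{1-\lambda}$.*

*Proof.* By (5), $Q_A(u)$ and $Q_B(u)$ are at most $C(M^{1/2}u^{-1/q}+(M/u)^{1/p})$. By (3),
$$\|\operatorname{Cov}(A,B)\|\le CM\big(M^{-\vartheta(1-2/q)}+M^{-(1+\vartheta)(1-2/p)}\big).$$
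We have $(1+\vartheta)(1-2/p)>(1+\kappa)(1-2/p)=\kappa$. Also $\vartheta(1-2/q)>\kappa$ for large $q$. Take $\lambda$ slightly larger than $\kappa$. ∎

For a centered stationary sequence $(Z_j)$ in $L^2$, write $Z(I)=\sum_{j\in I}Z_j$ and
$$v_i=\operatorname{Cov}\big(Z(0,2^i]\big),\qquad c_i=\operatorname{Cov}\big(Z(-2^i,0],Z(0,2^i]\big).$$
Then $v_{i+1}=2v_i+c_i+c_i^{\mathsf T}$, and
$$c_{i+1}-c_i=\operatorname{Cov}\big(Z(-2^{i+1},-2^i],Z(0,2^{i+1}]\big)+\operatorname{Cov}\big(Z(-2^i,0],Z(2^i,2^{i+1}]\big).\tag{6}$$
Each covariance in (6) is taken across a gap of $2^i$ indices.

**Lemma 5.** *Suppose that $\|c_0\|\le B$ and $\|c_{i+1}-c_i\|\le B2^{i(1-\lambda)}$ for all $i\ge0$, where $0<\lambda\ne1$. Then $v_\infty=\lim2^{-i}v_i$ exists, and*
$$\|v_i-2^iv_\infty\|\le C_\lambda B\,2^{i(1-\lambda)_+}.$$

*Proof.* Summation gives $\|c_i\|\le C_\lambda B2^{i(1-\lambda)_+}$. The recursion gives $v_\infty-2^{-i}v_i=\sum_{h\ge i}2^{-h-1}(c_h+c_h^{\mathsf T})$, and this series is dominated by a geometric one. ∎

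## 4. Decoupling by a coboundary

In this section $\Sigma=I_d$.

**Proposition.** *There is $\mu>\kappa$ with the following property. For every large integer $L$ there are an integer $\ell\le L/4$, nondecreasing in $L$, and a random vector $\xi_0$ living on $(-\ell,\ell]$, with $\|\xi_0\|_q\le C_q\sqrt\ell$ for all $q<\infty$, such that*
$$\xi_j=\xi_0\circ T^{jL},\qquad Z_j=S((j-1)L,jL]+\xi_j-\xi_{j-1}$$
*satisfy*
$$\beta\big(\mathcal F(-\infty,(j-2)L+\ell]\vee\sigma(Z_{j-1}),\ Z_j\big)\le CL^{-\mu},\tag{7}$$
$$\|\operatorname{Cov}(Z_j)-LI_d\|\le CL^{1-\kappa}.\tag{8}$$

The sequence $(Z_j)$ is centered and stationary. The $\sigma$-field in (7) contains $\sigma(Z_h:h<j)$.

### 4.1 Choice of the window

Fix an integer $K>p$ so large that $\gamma=(p-2)/(K-2)$ satisfies
$$\theta(1-2\gamma)\ge\kappa+(d+1)\gamma.\tag{9}$$
Put
$$\ell=\lceil L^{1-\gamma}\rceil,\qquad m=\lceil L^{1-2\gamma}\rceil,\qquad\delta=\sqrt{\ell/L},\qquad\Lambda=\log L.$$
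Since $\gamma K/2=\kappa+\gamma$, we have
$$\delta^K\asymp L^{-\kappa-\gamma},\qquad\ell^{-\kappa}\delta^{p-K}\asymp1.\tag{10}$$
Define
$$Y_j=\ell^{-1/2}S((j-1)\ell,j\ell],\qquad U=Y_{-K}+\dots+Y_0,\qquad V=Y_1+\dots+Y_{K+1}.$$

**Lemma 6.** *If $Y$ is one of $Y_j,U,V$, then $E\min(|Y|,1/\delta)^K\le C$.*

*Proof.* By (5), $P(|Y|>z)\le C(z^{-K-1}+\ell^{-\kappa}z^{-p})$. Integrate against $Kz^{K-1}dz$ over $[1,1/\delta]$. The result is at most $C+C\ell^{-\kappa}\delta^{p-K}$, which is bounded by (10). ∎

Put $\bar U=U\mathbf 1\{|U|\le1/\delta\}$ and $\bar V=V\mathbf 1\{|V|\le1/\delta\}$. Lemma 6 gives
$$\|\bar U\|_K+\|\bar V\|_K\le C,\qquad P(\bar U\ne U)+P(\bar V\ne V)\le C\delta^K.\tag{11}$$

As $L\to\infty$, the vector $(Y_{-K},\dots,Y_{K+1})$ converges in law to a vector of independent standard Gaussians $Y_j^\infty$. To see this, delete the last $\lceil\sqrt\ell\rceil$ summands of each block. This changes each $Y_j$ by $o(1)$ in $L^2$. Then apply (2) and (H1) to the characteristic functions.

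### 4.2 The corrector

**Lemma 7.** *There are $\eta>0$ and $C$ such that, for every large $L$, there is a continuous function $h_L:\mathbb R^{2d}\to\mathbb R^d$ with $|h_L|\le C$ for which $\chi=h_L(Y_0,Y_1)+\eta\zeta_0$ satisfies*
$$\operatorname{Cov}\big((\bar U+\chi)^{\mathbf a},(\bar V-\chi)^{\mathbf b}\big)=0\tag{12}$$
*for all multi-indices with $|\mathbf a|+|\mathbf b|<K$.*

*Proof.* Let $\mathcal M$ be the finite-dimensional space of real polynomials in $(s,t)\in\mathbb R^{2d}$ spanned by the monomials $s^{\mathbf a}t^{\mathbf b}$ with $|\mathbf a|,|\mathbf b|\ge1$ and $|\mathbf a|+|\mathbf b|<K$. Summing over these indices, put
$$\Psi(A,B)=\sum\operatorname{Cov}(A^{\mathbf a},B^{\mathbf b})\frac{s^{\mathbf a}t^{\mathbf b}}{\mathbf a!\,\mathbf b!}\in\mathcal M.$$
We must solve $\Psi(\bar U+\chi,\bar V-\chi)=0$. When $A,B$ have exponential moments, $\Psi(A,B)$ is the Taylor polynomial of degree $K-1$ of $\operatorname{Cov}(e^{s\cdot A},e^{t\cdot B})$.

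*Step 1: the linearization at the Gaussian limit is onto.* Form $U^\infty,V^\infty$ from the $Y_j^\infty$. They are independent, so $\Psi(U^\infty,V^\infty)=0$. For bounded $h=h(Y_0^\infty,Y_1^\infty)$ with values in $\mathbb R^d$, let
$$\mathcal Dh=\frac d{d\epsilon}\Psi(U^\infty+\epsilon h,V^\infty-\epsilon h)\Big|_{\epsilon=0}.$$
Put $P_h(s,t)=Eh(Y_0^\infty+s,Y_1^\infty+t)$. By the Gaussian shift formula, $\mathcal Dh$ is the Taylor polynomial of degree $K-1$ of
$$e^{(K+1)(|s|^2+|t|^2)/2}\,\big[(s-t)\cdot P_h(s,t)-s\cdot P_h(s,0)+t\cdot P_h(0,t)\big].\tag{13}$$
Its coefficients are Gaussian integrals of $h$ against polynomials. So (13) extends $\mathcal D$ to a continuous linear map from Gaussian $L^2$ to $\mathcal M$.

Let $\Pi\in\mathcal M$. The polynomial $\Pi(s,t)-\Pi(s,s)$ vanishes when $s=t$. It therefore equals $(s-t)\cdot P(s,t)$ for some $\mathbb R^d$-valued polynomial $P$. The map $h\mapsto P_h$ sends Hermite polynomials to monomials, so $P=P_h$ for a polynomial $h$.

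Since $\Pi(s,0)=\Pi(0,t)=0$, we have $s\cdot P(s,0)=-\Pi(s,s)$ and $t\cdot P(0,t)=0$. The bracket in (13) is therefore exactly $\Pi$. Multiplication by the exponential in (13), followed by truncation, is a unipotent linear map of $\mathcal M$. Hence $\mathcal D$ is onto.

Bounded continuous functions are dense in $L^2$, so their image under $\mathcal D$ is a dense subspace of $\mathcal M$, which is all of $\mathcal M$. Choose bounded continuous $f_1,\dots,f_r$ such that $\mathcal Df_1,\dots,\mathcal Df_r$ is a basis of $\mathcal M$. Use this basis to identify $\mathcal M$ with $\mathbb R^r$.

*Step 2: solving the equations.* For $w\in\mathbb R^r$ and $\eta\in\mathbb R$, put
$$\chi_{w,\eta}=\sum_iw_if_i(Y_0,Y_1)+\eta\zeta_0,\qquad\Phi_L(w,\eta)=\Psi(\bar U+\chi_{w,\eta},\bar V-\chi_{w,\eta}).$$
Define $\Phi_\infty$ in the same way from the Gaussian limit, without truncation.

These maps are polynomials in $(w,\eta)$ of degree less than $K$. Their coefficients are built from expectations of $\bar U^{\mathbf a}\bar V^{\mathbf b}\zeta_0^{\mathbf c}f(Y_0,Y_1)$, where $f$ is bounded and continuous and $|\mathbf a|+|\mathbf b|+|\mathbf c|<K$. These variables are uniformly integrable by (11). So weak convergence gives $\Phi_L\to\Phi_\infty$ locally uniformly.

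By Step 1, $\Phi_\infty(w,0)=w+O(|w|^2)$. Fix $r_0>0$ with $|\Phi_\infty(w,0)-w|\le r_0/3$ on the ball $|w|\le r_0$. Then fix $\eta>0$ with $|\Phi_\infty(w,\eta)-w|\le2r_0/3$ on this ball. For all large $L$, the map $w\mapsto w-\Phi_L(w,\eta)$ sends the ball into itself. By Brouwer's theorem it has a fixed point $w$, and there $\Phi_L(w,\eta)=0$. Take $h_L=\sum w_if_i$. ∎

We define
$$\xi_0=\sqrt\ell\,\chi.$$
This vector lives on $(-\ell,\ell]$ and has the moments required in the Proposition.

Suppose that $|s|,|t|\le\Lambda^2/\sqrt L$. Put $A=\sqrt\ell\,s\cdot(\bar U+\chi)$ and $B=\sqrt\ell\,t\cdot(\bar V-\chi)$. By (12), the derivatives of $u\mapsto\operatorname{Cov}(e^{\mathrm iuA},e^{\mathrm iuB})$ of order less than $K$ vanish at $0$. Its $K$-th derivative is bounded by $C(\|A\|_K+\|B\|_K)^K\le C(\Lambda^2\delta)^K$. Apply Taylor's formula at $u=1$, and remove the truncation by (11). This gives
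$$\Big|\operatorname{Cov}\big(e^{\mathrm i\sqrt\ell\,s\cdot(U+\chi)},\,e^{\mathrm i\sqrt\ell\,t\cdot(V-\chi)}\big)\Big|\le C(\Lambda^2\delta)^K.\tag{14}$$

### 4.3 Two estimates for characteristic functions

In the next two lemmas $I$ is an interval. The variables $F,G$ are arbitrary complex variables bounded by $1$, with $F$ living to the left of $I$ and $G$ to the right of $I$.

**Lemma 8 (screening).** *Let $|I|=K\ell$, $|s|\le\Lambda^2/\sqrt L$ and $A=e^{\mathrm is\cdot S(I)}$. For large $L$ we have $|EA|\ge1/2$ and*
$$\big|E[FAG]\,E[A]-E[FA]\,E[AG]\big|\le C\epsilon_L,\qquad\epsilon_L:=(\Lambda^2\delta)^K+\alpha(\ell).$$

*Proof.* Split $I$ into $K$ intervals of length $\ell$, and write $A=A_1\cdots A_K$ accordingly. By Lemma 6,
$$\|A_j-1\|_K\le\|\min(2,\Lambda^2\delta|Y_1|)\|_K\le C\Lambda^2\delta\to0.$$
This proves the first claim.

Let primes refer to an independent copy of the whole process, and put $D_j=A_jA_j'-1$. Twice the difference in the lemma equals
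$$E[(F-F')(G-G')AA']=\sum_{J\subset\{1,\dots,K\}}E\Big[(F-F')(G-G')\prod_{j\in J}D_j\Big].$$
By Hölder's inequality, the term $J=\{1,\dots,K\}$ is $O((\Lambda^2\delta)^K)$.

For any other $J$, choose $h\notin J$. The integrand is the product of
$$(F-F')\prod_{j\in J,\,j<h}D_j\qquad\text{and}\qquad(G-G')\prod_{j\in J,\,j>h}D_j.$$
The first factor has mean zero, because it changes sign when the two copies are exchanged. The two factors live on opposite sides of the $h$-th interval. Each is a sum of at most $2^K$ products of a function of the first copy and a function of the second, both bounded by $1$. Applying (2) in each copy shows that the covariance of the two factors is $O(\alpha(\ell))$. ∎

**Lemma 9 (damping).** *Let $|I|\ge L/2$ and $\Lambda^2/\sqrt L\le|s|\le\Lambda/\sqrt\ell$. For large $L$,*
$$\big|E[Fe^{\mathrm is\cdot S(I)}G]\big|\le C\Lambda^Cm^{-\theta}.$$

*Proof.* Put $b=\lceil4/|s|^2\rceil$ and $r=\lceil\Lambda^2\rceil$. For large $L$ we have $m\le b\le5L/\Lambda^4$, so $(2r+1)b\le L/2$. Starting at the left end of $I$, lay down consecutive intervals
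$$I_0',\ I_1,\ I_1',\ \dots,\ I_r,\ I_r',\qquad|I_j|=b,\quad|I_j'|=m.$$
Absorb the contribution of the rest of $I$ into $G$.

Put $A_j=e^{\mathrm is\cdot S(I_j)}$ and $D_j=e^{\mathrm is\cdot S(I_j')}-1$. We have $2\le|s|\sqrt b\le3$, and the characteristic functions in (H1) converge locally uniformly. Hence, for large $L$,
$$|EA_j|\le\tfrac12,\qquad E|D_j|\le C|s|\sqrt m\le C\Lambda L^{-\gamma/2}.$$

Fix an integer $k\ge2\theta/\gamma$. Write $D_J=\prod_{j\in J}D_j$ for $J\subset\{0,\dots,r\}$. Grouping subsets by their $k$ smallest elements gives
$$\prod_{j=0}^r(1+D_j)=\sum_{|J|<k}D_J+\sum_{|J|=k}D_J\prod_{j>\max J}(1+D_j).$$
Multiply by $FG\prod_jA_j$ and take expectations. There are at most $(r+2)^k$ terms.

Since $|1+D_j|=1$, a term with $|J|=k$ has modulus at most $E|D_J|$. By (2), this is at most $(C\Lambda L^{-\gamma/2})^k+C\alpha(m)$.

In a term with $|J|<k$, cut at every interval $I_j'$ with $j\notin J$. The integrand splits into at most $r+2$ factors at mutual distance at least $m$. The product of their sup norms is at most $2^k$, and at least $r-2k$ of them are single factors $A_j$. By (2), the term has modulus at most $C(2^{-r}+r\alpha(m))$.

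Finally, $L^{-k\gamma/2}$, $2^{-r}$ and $\alpha(m)$ are all $O(m^{-\theta})$. ∎

### 4.4 Proof of (7)

By stationarity take $j=1$. Put $\mathcal G=\mathcal F(-\infty,-L+\ell]$ and
$$\phi(s,t)=E[e^{\mathrm is\cdot Z_0+\mathrm it\cdot Z_1}\mid\mathcal G]-E[e^{\mathrm is\cdot Z_0}\mid\mathcal G]\,Ee^{\mathrm it\cdot Z_1}.$$
Then
$$E|\phi(s,t)|=\sup_{F_0}\big|\operatorname{Cov}(F_0e^{\mathrm is\cdot Z_0},e^{\mathrm it\cdot Z_1})\big|,$$
where $F_0$ ranges over $\mathcal G$-measurable variables with $|F_0|\le1$. We distinguish three ranges of $\omega=\max(|s|,|t|)$.

*Low frequencies: $\omega\le\Lambda^2/\sqrt L$.* Define
$$A_-=e^{\mathrm is\cdot S(-(K+1)\ell,-\ell]},\qquad B_-=e^{\mathrm is\cdot(S(-\ell,0]+\xi_0)},$$
$$B_+=e^{\mathrm it\cdot(S(0,\ell]-\xi_0)},\qquad A_+=e^{\mathrm it\cdot S(\ell,(K+1)\ell]}.$$
For $L\ge(K+2)\ell$ we can write
$$F_0e^{\mathrm is\cdot Z_0}=FA_-B_-,\qquad e^{\mathrm it\cdot Z_1}=B_+A_+G.$$
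Here $F$ lives on $(-\infty,-(K+1)\ell]$, $G$ lives on $((K+1)\ell,\infty)$, and $B_\pm$ live on $(-\ell,\ell]$.

Put $u=E[FA_-]/EA_-$ and $v=E[A_+G]/EA_+$, so that $|u|,|v|\le2$. Applying Lemma 8 across $A_-$ and across $A_+$ gives
$$\begin{aligned}
E[FA_-B_-B_+A_+G]&=uv\,E[A_-B_-B_+A_+]+O(\epsilon_L),\\
E[FA_-B_-]&=u\,E[A_-B_-]+O(\epsilon_L),\\
E[B_+A_+G]&=v\,E[B_+A_+]+O(\epsilon_L).
\end{aligned}$$
The covariance to be bounded is therefore $uv\operatorname{Cov}(A_-B_-,B_+A_+)+O(\epsilon_L)$. The last covariance is the one in (14). By (9) and (10),
$$E|\phi(s,t)|\le C\epsilon_L\le C\Lambda^CL^{-\kappa-\gamma}.$$

*Intermediate frequencies: $\Lambda^2/\sqrt L<\omega\le\Lambda/\sqrt\ell$.* If $|s|=\omega$, apply Lemma 9 with $I=(-L+\ell,-\ell]$ to both $E[F_0e^{\mathrm is\cdot Z_0+\mathrm it\cdot Z_1}]$ and $E[F_0e^{\mathrm is\cdot Z_0}]$. If $|t|=\omega$, apply it with $I=(\ell,L-\ell]$ to the first of these and to $Ee^{\mathrm it\cdot Z_1}$. In both cases,
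$$E|\phi(s,t)|\le C\Lambda^Cm^{-\theta}.$$

*High frequencies: $\omega>\Lambda/\sqrt\ell$.* The pair $(Z_0,Z_1)$ contains the summand $\eta\sqrt\ell\,(\zeta_0,\zeta_L-\zeta_0)$. This summand is independent of $\mathcal G$ and of the rest of the pair, taken jointly. Since $|s-t|^2+|t|^2\ge(|s|^2+|t|^2)/3$, we get
$$|\phi(s,t)|\le2\exp\big(-\eta^2\ell(|s|^2+|t|^2)/6\big).$$

Integrating over the three ranges and using (9),
$$\iint E|\phi|\,ds\,dt\le C\Lambda^C\big(L^{-d-\kappa-\gamma}+\ell^{-d}m^{-\theta}\big)+Ce^{-\eta^2\Lambda^2/12}\le C\Lambda^CL^{-d-\kappa-\gamma}.\tag{15}$$

Because of the Gaussian summand, $(Z_0,Z_1)$ has a conditional density $f$ given $\mathcal G$. Let $f_0$ be its first marginal, and let $f_1$ be the unconditional density of $Z_1$. The left side of (7) equals
$$\tfrac12E\iint|f(z_0,z_1)-f_0(z_0)f_1(z_1)|\,dz_0\,dz_1.$$
By Fourier inversion, the integrand is at most $\iint|\phi|$. Use this bound where $|z_0|,|z_1|\le y$, and bound the integrand by $f+f_0f_1$ elsewhere. By (15), the left side of (7) is at most
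$$Cy^{2d}\Lambda^CL^{-d-\kappa-\gamma}+2P(|Z_1|>y).$$

Take $y=L^{1/2+\gamma/(4d)}$. The first term is $C\Lambda^CL^{-\kappa-\gamma/2}$. Since $Z_1$ has size $L$, (5) with $q$ large bounds the second by $CL^{-\kappa-p\gamma/(4d)}$. This proves (7) with $\mu=\kappa+\gamma/(4d)$.

### 4.5 Proof of (8)

By (9), $\mu<\theta$. Take $\lambda>\kappa$ from Lemma 4 with $\vartheta=\mu$. By (7) and Lemma 4,
$$\|c_0\|=\|\operatorname{Cov}(Z_0,Z_1)\|\le CL^{1-\lambda}.$$

The correctors telescope, so each sum in (6) has size $2^iL$. The two sums in each covariance live at distance at least $2^iL-2\ell\ge2^iL/2$. Lemma 4 gives $\|c_{i+1}-c_i\|\le C(2^iL)^{1-\lambda}$.

Finally, $Z(0,J]=S_{JL}+\xi_J-\xi_0$, so $v_\infty=LI_d$. Lemma 5 with $i=0$ and $B=CL^{1-\lambda}$ gives (8). The Proposition is proved. ∎

## 5. Proof of Theorem 3

Conditions (H1)–(H3) are preserved by linear maps. After a change of coordinates, $\Sigma$ is diagonal with entries $1$ and $0$. It therefore suffices to treat two cases: $\Sigma=I_d$, and $d=1$ with $\Sigma=0$.

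### 5.1 Blocks

Given an exponent $\mu>\kappa$, choose $\tau\in(0,1/2)$ with $(1-\tau)(1+\mu)>p/2$. Then fix $q>p/\tau$. For large $\nu$ put
$$n=2^\nu,\qquad x=n^{1/p},\qquad N=n/L,$$
where $L$ is the power of $2$ in $[x^{2-2\tau},2x^{2-2\tau})$. The dependence on $\nu$ is suppressed. These choices give
$$\sum_\nu NL^{-\mu}<\infty,\qquad\sum_\nu N(\sqrt L/x)^q<\infty.\tag{16}$$
For every $\epsilon>0$, the monotonicity and integrability of $H_q$ give $\sum_\nu nH_q(\epsilon x)<\infty$. So by (H3),
$$\sum_\nu N\,P\Big(\max_{k\le L}|S_k|>\epsilon x\Big)<\infty.\tag{17}$$

By the Borel–Cantelli lemma, the largest oscillation of $S$ over the blocks $[(j-1)L,jL]$, $N<j\le2N$, is $o(x)$ a.s. The same holds for any Brownian motion, by (16). It is thus enough to construct $W$ with
$$\max_{N+1\le J\le2N}\big|S_{JL}-S_{n+L}-W(JL)+W(n+L)\big|=o(x)\quad\text{a.s.}\tag{18}$$
Indeed, the oscillation of $S-W$ over $[2^\nu,2^{\nu+1}]$ is then $o(2^{\nu/p})$, and summing over $\nu$ gives (1).

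### 5.2 The case $\Sigma=I_d$

Take $\mu$ from the Proposition. At level $\nu$, apply the Proposition with block length $L$, and retain the $Z_j$ with $N+2\le j\le2N$. By (16) and the moment bound on $\xi_0$,
$$\max_{N<j\le2N}|\xi_j|=o(x)\quad\text{a.s.}\tag{19}$$

*Step 1: independent blocks.* List the retained vectors of all levels in time order. At level $\nu$, every vector preceding $Z_j$ is measurable for the $\sigma$-field in (7). For vectors of earlier levels, this is because they live on $(-\infty,n+\ell]$ and $j\ge N+2$.

Apply Berbee's lemma successively, with $\mathcal A$ generated by the preceding vectors and with a fresh uniform variable each time. Each new vector $Z_j^*$ is independent of the preceding vectors and the preceding uniforms, taken jointly. It is therefore independent of the preceding starred vectors. So the $Z_j^*$ of all levels are mutually independent, and each has the law of the corresponding $Z_j$. By (7), (16) and Borel–Cantelli, almost surely $Z_j^*=Z_j$ with only finitely many exceptions.

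*Step 2: truncation.* Let $Z$ have the law of the blocks at level $\nu$. Put $\psi(u)=\min(u,u^q)$ and $\pi_\nu=NE\psi(|Z|/x)$. By (H3) and the moments of $\xi_0$,
$$P(|Z|>y)\le C\min\{1,(\sqrt L/y)^{q+1}\}+LH_{q+1}(y/2).$$
Since $\psi'(u)\le q\psi(u)/u$, it follows that
$$\pi_\nu\le CN(\sqrt L/x)^q+C\int_0^\infty x^p\psi(y/x)H_{q+1}(y/2)\,\frac{dy}y.$$
The numbers $x$ form a geometric sequence and $1<p<q$, so $\sum_\nu x^p\psi(y/x)\le Cy^p$. Therefore
$$\sum_\nu\pi_\nu<\infty.\tag{20}$$

Put $\bar Z_j=Z_j^*\mathbf 1\{|Z_j^*|\le x\}-E[Z\mathbf 1\{|Z|\le x\}]$. Since $EZ=0$,
$$NP(|Z|>x)\le\pi_\nu,\qquad N\big|E[Z\mathbf 1\{|Z|\le x\}]\big|\le x\pi_\nu,\qquad NE|\bar Z_j|^q\le2^qx^q\pi_\nu.\tag{21}$$
By the first two bounds and (20), replacing $Z_j^*$ by $\bar Z_j$ changes the partial sums at level $\nu$ by $o(x)$, uniformly and almost surely.

Let $\Gamma=\operatorname{Cov}(\bar Z_j)$. By (5), and since $(\sqrt L/x)^q\le Cx^{-p}$ and $L\le2x^2$,
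$$\|\Gamma-\operatorname{Cov}(Z)\|\le2E[|Z|^2\mathbf 1\{|Z|>x\}]\le C\big(x^2(\sqrt L/x)^q+Lx^{2-p}\big)\le CL^{1-\kappa}.$$
Together with (8), this gives
$$\|\Gamma-LI_d\|\le CL^{1-\kappa},\qquad\|\Gamma^{1/2}-\sqrt L\,I_d\|\le CL^{1/2-\kappa}.\tag{22}$$

*Step 3: Gaussian coupling.* By (22), inequality (4) applies to the $\bar Z_j$ for large $\nu$. Realize this coupling at each level with a fresh uniform variable, and write the Gaussian vectors as $\Gamma^{1/2}g_j$. The $g_j$ of all levels are then independent standard Gaussian vectors. By (4) and (21),
$$P\Big(\max_{J\le2N}\Big|\sum_{j=N+2}^J(\bar Z_j-\Gamma^{1/2}g_j)\Big|>\epsilon x\Big)\le C\epsilon^{-q}\pi_\nu.$$
By Doob's inequality and (22),
$$P\Big(\max_{J\le2N}\Big|\sum_{j=N+2}^J(\Gamma^{1/2}-\sqrt L\,I_d)g_j\Big|>\epsilon x\Big)\le\frac{CnL^{-2\kappa}}{\epsilon^2x^2}\le C\epsilon^{-2}x^{-(1-2\tau)(p-2)}.$$
Both bounds are summable in $\nu$.

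The retained blocks are disjoint time intervals. So we can construct a standard Brownian motion $W$ whose increment over each retained block is $\sqrt L\,g_j$. Use independent Brownian bridges inside these blocks and independent increments elsewhere. Since
$$\sum_{j=N+2}^JZ_j=S_{JL}-S_{n+L}+\xi_J-\xi_{N+1},$$
Steps 1–3 and (19) prove (18).

### 5.3 The case $d=1$, $\Sigma=0$

Here $W=0$. Take $\lambda\in(\kappa,\theta)$ from Lemma 4 with $\vartheta=\theta$, and use the blocks of §5.1 with $\mu=\lambda$. Apply (6) and Lemmas 4 and 5 to $(X_j)$ itself, for which $v_\infty=0$. This gives
$$ES_{2^i}^2\le C\,2^{i(1-\lambda)_+}.$$

*Suppose $\lambda<1$.* Decomposing $(0,JL]$ into dyadic intervals gives
$$\Big\|\max_{J\le N}|S_{JL}|\Big\|_2\le\sum_{h=0}^{\log_2N}\big(N2^{-h}ES_{2^hL}^2\big)^{1/2}\le C(nL^{-\lambda})^{1/2}.$$
Since $nL^{-\lambda}/x^2\le2NL^{-\lambda}$, (18) follows from (16), Chebyshev's inequality and stationarity.

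*Suppose $\lambda>1$.* The sums $S_{2^i}$ are then bounded in $L^2$, and we use the classical coboundary argument (see [2, Chapter 8]). Let $g$ be a weak $L^2$ limit point of $S_{2^i}$, and let $g'$ be one of $-S(-2^i,0]$. By (3), $X_k\to0$ weakly as $|k|\to\infty$. Hence
$$g-g\circ T=X_1=g'-g'\circ T.$$
So $g-g'$ is centered and invariant. Strong mixing implies ergodicity [25], so $g=g'$ a.s.

Put $g_k=g\circ T^k$. Then $S_L=g_0-g_L$, where $g_0$ lives on $(-\infty,0]$ and $g_L$ lives on $(L,\infty)$. If $y$ is so large that $P(|g|>y)\le1/2$, then
$$\begin{aligned}
P(|g|>2y)&\le P(|S_L|>y)+P(|g_0|>2y,\ |g_L|>y)\\
&\le P(|S_L|>y)+\tfrac12P(|g|>2y)+\alpha(L).
\end{aligned}$$
Take $y=\epsilon x$. By (16), (17) and $\theta>\lambda$, we get $\sum_\nu NP(|g|>2\epsilon x)<\infty$. Thus $\max_{N<J\le2N}|g_{JL}|=o(x)$ a.s., which gives (18).

This completes the proof of Theorem 3, and hence of Theorems 1 and 2. ∎
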